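\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\rdel}{\rho_{\mathrm{del}}}
\newcommand{\rham}{\rho_{\mathrm{Ham}}}
\newcommand{\ldel}{\lambda_{\mathrm{del}}}
\newcommand{\lham}{\lambda_{\mathrm{Ham}}}

\title{Deletion codes beyond the greedy bound\\
by transference from the Hamming metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Levenshtein's greedy argument gives codes of length $n$ that correct $t$
deletions with redundancy about $2t\log(n/t)$. We show that the
coefficient $2$ can be lowered if and only if it can be lowered in the
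Gilbert--Varshamov bound for binary codes correcting $t$ substitutions.
The equivalence holds over every fixed alphabet, for $t$ of any
polynomial order $n^\gamma$ with $\gamma<1$, and for a small constant
fraction of deletions. Quantitatively, a coefficient $2-\eta$ for
substitutions yields $2-\eta^2/4$ for deletions. Starting from BCH codes,
we obtain, for all $t\le n^{1/2-\varepsilon}$, deletion codes that are
larger than the greedy bound by a factor $n^{\Omega(t)}$. For
$t=n^{o(1)}$ the coefficient is $7/4$. The upper bounds hold for every
family of bounded substring edits whose edit graph has no triangle,
including bursts of a fixed length. The proof writes each codeword as a
sparse perturbation of a random reference word. Words with a common
reference are separated by a code in the Hamming metric. A conflict
between words with different references can be examined from either
side, and it is rarely expensive from both.
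\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{The problem}

Let $\Sigma$ be a fixed alphabet with $q\ge2$ letters. A code
$\cC\subseteq\Sigma^n$ \emph{corrects $t$ deletions} if no two of its
words have a common subsequence of length $n-t$. We measure its
\emph{redundancy} $\log(q^n/|\cC|)$ in bits; all logarithms have base
two. Let $\rdel(n,t)$ be the least redundancy of such a code. Let
$\rham(n,t)$ be the least redundancy of a \emph{binary} code of length
$n$ that corrects $t$ substitutions, that is, one with minimum Hamming
distance at least $2t+1$.

When $n/t$ is large, both quantities have order $t\log(n/t)$, and we ask
for the leading coefficients. To define them, consider the ratio
$\rho(n,t)/(t\log(n/t))$, where $\rho$ is $\rdel$ or $\rham$, in one of
the following \emph{regimes}.
\begin{itemize}
\item \emph{The regime $\gamma$}, for $0\le\gamma<1$. Take the supremum
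of the upper limits of the ratio along all sequences with $t\to\infty$
and $\log t/\log n\to\gamma$.
\item \emph{The linear regime.} Take the same supremum over sequences
with $n\to\infty$ and $t/n\to\tau>0$, and then the upper limit as
$\tau\to0$.
\end{itemize}
In a given regime we denote the two resulting numbers by $\ldel$ and
$\lham$.

\subsection{The bounds known}\label{sec:bounds}

A word is confusable with at most $(n/t)^{2t}2^{O(t)}$ others, so
Levenshtein's greedy choice~\cite{Lev66,Lev02} gives
\begin{equation}
   \rdel(n,t)\le 2t\log(n/t)+O(t).
\label{eq:greedy}
\end{equation}
Sphere packing gives a lower bound with half this leading term. Thus
$1\le\ldel\le2$. For fixed $t\ge2$, Alon, Bourla, Graham, He and
Kravitz~\cite{Alon} subtracted $\log\log n$ from \eqref{eq:greedy}. En
Gad~\cite{EnGad} recently obtained $(2t-1)\log n+O_t(\log\log n)$, the
first polynomial gain in the size of the code. This gain is at most a
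factor $n$ whatever the value of $t$, so it does not affect $\ldel$. To
our knowledge, $\ldel<2$ has not been established in the literature in
any regime.

For substitutions, the Hamming bound and the Gilbert--Varshamov
bound~\cite{Gilbert,Varshamov} likewise give $1\le\lham\le2$. Here more
is known. Binary BCH codes~\cite{BRC,Hocquenghem} have redundancy at most
$t\log(2n)$, so $\lham\le1/(1-\gamma)<2$ for $\gamma<1/2$. Whether
$\lham<2$ in the linear regime is a classical open problem. It asks
whether the binary Gilbert--Varshamov bound fails to be tight to first
order at small relative distance.

\subsection{The result}

\begin{theorem}\label{thm:equiv}
For every alphabet and in every regime,
\[
   \lham\ \le\ \ldel\ \le\ 2-\frac{(2-\lham)^2}{4}.
\]
In particular, $\ldel<2$ if and only if $\lham<2$.
\end{theorem}

For a small fraction $\tau$ of deletions, the greedy bound gives
redundancy $(2+o(1))\tau\log(1/\tau)$ per letter. By
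Theorem~\ref{thm:equiv}, the question whether this is optimal is
\emph{equivalent} to the classical question for binary substitutions.
Where that question has been settled, we get an unconditional
improvement.

\begin{theorem}\label{thm:bch}
Let $n$ be sufficiently large, let $1\le t\le\sqrt n$, and put
$\gamma=\log t/\log n$. Then
\[
   \rdel(n,t)\le
   \left(2(1-\gamma)-\frac{(1-2\gamma)^2}{4(1-\gamma)}\right)t\log n
   +O(t\log\log n),
\]
where the implied constant depends only on $q$.
\end{theorem}

The first term in parentheses is the greedy bound. The codes are
therefore larger than that bound by a factor $n^{\Omega_\varepsilon(t)}$
throughout the range $t\le n^{1/2-\varepsilon}$. This is the whole range
of exponents in which BCH codes improve on the Gilbert--Varshamov bound.
For $t=n^{o(1)}$ the redundancy is $(7/4+o(1))\,t\log n$.

Both upper bounds come from a statement about general local errors. A
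\emph{rule set} $\cR$ is a finite nonempty set of pairs $(U,V)$ of
distinct words, closed under exchanging $U$ and $V$. Either word may be
empty. An \emph{edit} replaces a substring $U$ by $V$ for some
$(U,V)\in\cR$. The \emph{edit graph} on $\Sigma^*$ joins words that
differ by one edit, and $d$ denotes distance in this graph. A code
\emph{corrects $t$ edits} if its words are at pairwise distance more than
$2t$. We call $\cR$ \emph{triangle-free} if its edit graph has no
triangle. The following rule sets have bipartite edit graphs and so are
triangle-free:
\begin{itemize}
\item insertions and deletions of single letters;
\item insertions and deletions of bursts of exactly $b$ letters, or
tandem duplications of length exactly $b$ together with their inverses;
\item all replacements with $|U|,|V|\le b$ and $|U|-|V|$ odd, such as a
deletion accompanied by arbitrary damage to the surrounding letters;
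\item transpositions of adjacent letters.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $\cR$ be a triangle-free rule set. There are constants $C$ and $N_0$,
depending only on $\Sigma$ and $\cR$, with the following property. Let
$t\ge1$ and $N=n/t\ge N_0$, and put
\[
   m=2|\cR|n,\qquad t'=t+2\lfloor t/\log N\rfloor.
\]
Suppose $\{0,1\}^m$ has a colouring with $Q$ colours in which distinct
vectors at Hamming distance at most $2t'$ have different colours. Let
$\eta$ be the point of $[0,1]$ closest to $2-\log Q/(t\log N)$. Then some
code $\cC\subseteq\Sigma^n$ corrects $t$ edits and has redundancy at most
\[
   \bigl(2-\eta^2/4\bigr)\,t\log N+Ct\log\log N.
\]
\end{theorem}

Accordingly, Theorem~\ref{thm:bch} and the upper bound of
Theorem~\ref{thm:equiv} hold for each rule set in the list.

These results have three limitations. They do not reach the
sphere-packing coefficient $1$, and for fixed $t$ they improve on En
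Gad's bound only when $t\ge5$. Unlike his theorem, they do not allow
substitutions together with insertions and deletions, since these edits
form triangles. Finally, the codes are not explicit.

\subsection{Proof overview}\label{sec:idea}

We describe the case of BCH codes with $t$ large and fixed, ignoring
powers of $\log n$. Two words are in conflict if they are at distance at
most $2t$.

Given a word $x$, make about $\pi n$ well-separated random edits in it,
where $\pi$ is a small negative power of $n$. Call the set of edits a
\emph{view} of $x$, and the resulting word $c$ the \emph{reference}. Seen
from $c$, the word $x$ is a subset of the $O(n)$ neighbours of $c$. We
show that two conflicting words with the same reference give subsets that
differ in at most $2t$ elements. This uses the separation and the absence
of triangles. A BCH syndrome with $Q=n^t$ values therefore distinguishes
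the two words.

We now select pairs (reference, syndrome) at random, so sparsely that
each word belongs to a selected pair with some small probability
$\theta$. The remaining conflicts are between different pairs. A word has
$n^{2t}$ partners, so a union bound over partners would require
$\theta\le n^{-2t}$. It is better to take a union bound over their
references. Suppose $x'$ has reference $c'$, and the edits leading from
$x'$ to $x$ are far from those in the view of $x'$. Then $c'$ is also a
reference of $x$, for a view with $2t$ more edits. The total weight of
all such references is only $\pi^{-2t}$, and they call for
$1/\theta\ge Q\pi^{-2t}$.

An edit of the conflict that falls next to an edit of the view is
\emph{obstructed}. It cannot be added to the view, and it contributes a
factor $\pi n$ in place of $1/\pi$. Conflicts with up to $J$ obstructed
edits thus call for
\begin{equation}
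   1/\theta\ \ge\ Q\,\pi^{-2t}\,(n\pi^2)^{J}.
\label{eq:overview1}
\end{equation}
To resolve a conflict it suffices to discard one of its two words, and
each word brings its own view. If either view has few obstructions, we
discard the other word, at the cost \eqref{eq:overview1}. The views are
independent, so the probability that both have at least $J$ obstructions
is $\pi^{2J}$. For these conflicts the plain union bound needs only
\begin{equation}
   1/\theta\ \ge\ n^{2t}\pi^{2J}.
\label{eq:overview2}
\end{equation}
With $\pi=n^{-1/4}$ and $J=t/2$, both right-hand sides equal $n^{7t/4}$.

To treat all $t$ up to a constant fraction of $n$, we must work at the
scale $\log(n/t)$, at which a typical word has many repeated substrings.
We show that only $O(t/\log(n/t))$ repeats can affect any one conflict,
and that their cost is negligible.

\subsection{Organization}

Section~\ref{sec:views} defines the words we use and their views.
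Section~\ref{sec:common} treats words with a common reference, and
Section~\ref{sec:different} proves the estimates behind
\eqref{eq:overview1} and \eqref{eq:overview2}. Section~\ref{sec:main}
selects the code, proves the converse, and deduces the three theorems.
Sections~\ref{sec:related} and~\ref{sec:questions} cover related work and
open problems.

\section{Regular words and their views}\label{sec:views}

This section assigns a position to each edit, in a way that depends only
on the letters near it, and defines sparse sets of edits. Fix a
triangle-free rule set $\cR$ whose words have length at most $b$. Implied
constants depend only on $\Sigma$ and $\cR$. We assume that $N=n/t$ is
sufficiently large, and put
\[
   k=\lceil4\log N\rceil>b,\qquad K=k+2b,\qquad W=30K,\qquad
   g=\lfloor t/\log N\rfloor .
\]
Factors $K^{O(t)}$ are absorbed by the error term of
Theorem~\ref{thm:main}, and so is $N^g\le2^t$. We number letters from
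zero and write $x[i:j)$ for the substring occupying positions
$i,\dots,j-1$. Intervals are clipped at the ends of the word. A
\emph{window} is a substring at a specified position.

\subsection{Regular words}

\begin{definition}[Regular words]
A \emph{self-matching of size $h$} in $x$ consists of positions
$i_1,\dots,i_h$ and $j_1,\dots,j_h$ of windows of length $k$ such that,
for all applicable $a$,
\[
   i_{a+1}\ge i_a+k,\quad j_{a+1}\ge j_a+k,\quad i_a\ne j_a,\quad
   x[i_a:i_a+k)=x[j_a:j_a+k).
\]
A word of length $n$ is \emph{regular} if it has no self-matching of size
$g+1$. A window is \emph{periodic} if it has length $K$ and a period of
length at most $2b$.
\end{definition}

\begin{lemma}[Most words are regular]\label{lem:regular}
At least half of the words in $\Sigma^n$ are regular. A regular word has
at most $g$ pairwise disjoint periodic windows.
\end{lemma}

\begin{proof}
Fix the positions of a self-matching of size $h=g+1$. The map
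$i_a+r\mapsto j_a+r$, for $0\le r<k$, is increasing and has no fixed
point, so it has no cycle. The $kh$ required equalities between letters
therefore form a forest, and a uniform word satisfies them with
probability $q^{-kh}\le N^{-4h}$. Since $h>t/\log N$, the positions can
be chosen in at most $\binom nh^2\le(eN\log N)^{2h}$ ways. The product of
these bounds is at most $1/2$.

A periodic window contains two equal windows of length $k$ at different
positions. Hence $g+1$ disjoint periodic windows would give a
self-matching of size $g+1$.
\end{proof}

The next lemma says that changes on opposite sides of a nonperiodic
window cannot cancel.

\begin{lemma}[Comparison]\label{lem:compare}
Suppose that
\[
   A_0u_1A_1\cdots u_sA_s=A_0u'_1A_1\cdots u'_sA_s,
\]
that $|u_i|$ and $|u_i'|$ differ by at most $2b$ for each $i$, and that
each $A_i$ with $0<i<s$ begins with a nonperiodic window of length $K$.
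Then $u_i=u_i'$ for all $i$.
\end{lemma}

\begin{proof}
Otherwise take the first $i$ with $u_i\ne u_i'$. The lengths of these two
words must differ, say by $\Delta$, and $i<s$ because the total lengths
agree. Then $A_i$ occurs in one word at two positions $\Delta$ apart. So
$A_i$ has period $\Delta\le2b$, a contradiction.
\end{proof}

\subsection{Moves and views}

Different edits of $x$ may produce the same neighbour $x^*$. We call them
the \emph{descriptions} of $x^*$. The \emph{site} of $x^*$ is the length
of the longest common prefix of $x$ and $x^*$.

\begin{lemma}[Sites are local]\label{lem:site}
If an edit starting at position $i$ produces a neighbour with site $p$,
then $p\ge i$. If $p\ge i+2K$, then both $x[i+b:i+b+K)$ and $x[p-K:p)$
are periodic.
\end{lemma}

\begin{proof}
The first $i$ letters are unchanged. Suppose $p\ge i+2K$, and let the
edit change the length by $\Delta$. Then $\Delta\ne0$, since otherwise
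the two words would differ before position $i+b$. For $i+b\le j<p$ we
have $x_j=x^*_j=x_{j-\Delta}$. Thus $x[i+b:p)$ has period $|\Delta|\le b$.
\end{proof}

\begin{definition}[Moves, views and references]
A \emph{move} of $x$ is a neighbour whose site $p$ is such that
$x[p-W:p+W)$ contains no periodic window. Its \emph{frame} is
$x[p-2K:p+K)$. A \emph{view} of $x$ is a set $D$ of moves whose sites are
pairwise at least $W$ apart. Its \emph{reference} $x[D]$ is the word
obtained by making all these moves.
\end{definition}

By Lemma~\ref{lem:site}, every description of a move starts in
$(p-2K,p]$ and so lies in the frame. The frames of a view are disjoint,
so $x[D]$ does not depend on the descriptions chosen. Each position is
the site of at most $2K|\cR|$ moves.

\section{Words with a common reference}\label{sec:common}

We now show that, for words sharing a reference, the edit graph behaves
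like a hypercube. This is the only part of the proof that uses the
absence of triangles.

\subsection{Zones}

Suppose a word $y$ carries two families of edits, and within each family
the starting positions are at least $27K$ apart. Pair two edits from
different families if their starting positions differ by less than $10K$.
Each edit has at most one partner. A \emph{zone} is the smallest window
containing a pair of edits or an unpaired edit. Listing the zones
$w_1,\dots,w_s$ from left to right, we can write $y$ and the results of
applying the two families as
\begin{equation}
   A_0w_1A_1\cdots w_sA_s,\qquad
   A_0u_1A_1\cdots u_sA_s,\qquad
   A_0u'_1A_1\cdots u'_sA_s.
\label{eq:zones}
\end{equation}
Each of $u_i$ and $u_i'$ equals $w_i$ or arises from it by one edit. We
have $|w_i|\le10K+b$, and the \emph{separators} $A_1,\dots,A_{s-1}$ have
length at least $9K$.

In both applications below, each edit makes or undoes a move of some word
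in \eqref{eq:zones}. In that word, the first $K$ letters of the separator
following the zone lie within distance $W$ of the site of the move. They
are therefore not periodic, and Lemma~\ref{lem:compare} applies.

\begin{lemma}[References determine views]\label{lem:injective}
Distinct views of one word have distinct references.
\end{lemma}

\begin{proof}
Choose descriptions for the moves of two views of $x$. Within a view they
start more than $W-2K$ apart, so we may form \eqref{eq:zones} with $y=x$.
If the references agree, Lemma~\ref{lem:compare} gives $u_i=u_i'$ for
every $i$. Each zone then contains one move from each view, and the two
moves are the same neighbour of $x$.
\end{proof}

\subsection{From edit distance to Hamming distance}

For a view $D$ of $x$ with reference $c$, put
\[
   L(x,D)=\bigl\{x[D\setminus\{e\}]:e\in D\bigr\}.
\]
Each element is obtained from $c$ by undoing one move, so $L(x,D)$ is a
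set of neighbours of $c$. Two distinct regular words $x,x'$ are in
\emph{conflict} if $d(x,x')\le2t$.

\begin{proposition}[A common reference]\label{prop:common}
If $x$ and $x'$ are in conflict and have views $D$ and $D'$ with the same
reference, then the symmetric difference of $L(x,D)$ and $L(x',D')$ has
between $1$ and $2t+4g$ elements.
\end{proposition}

\begin{proof}
Let $c$ be the reference. The edits of $c$ that undo the moves of one
view start at least $W-2K-b\ge27K$ apart. Form \eqref{eq:zones} with
$y=c$, so that the second and third words are $x$ and $x'$.

\emph{The contribution of one zone.} Let $c_i$ and $c_i'$ be obtained
from $c$ by replacing only $w_i$, by $u_i$ and by $u_i'$ respectively.
Then $L(x,D)$ consists of the $c_i$ that differ from $c$, and similarly
for $L(x',D')$. By Lemma~\ref{lem:compare}, neighbours of $c$ coming from
different zones are distinct. The symmetric difference therefore has size
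$\sum_id_i$, where $d_i=0$ if $c_i=c_i'$, $d_i=1$ if exactly one of them
is $c$, and $d_i=2$ otherwise. The sum is positive because $x\ne x'$.
Two neighbours of $c$ are never adjacent, so
\begin{equation}
   d(c_i,c_i')\ge d_i.
\label{eq:trianglefree}
\end{equation}

\emph{Cutting a path.} Fix a sequence of at most $2t$ edits from $x$ to
$x'$. Mark eight disjoint windows of length $k$ in each separator of $x$.
A marked window is \emph{spoiled} by the first edit that removes one of
its letters or inserts letters between two of them. Since $k>b$, one edit
spoils at most two marked windows. Call a separator \emph{broken} if all
its marked windows are spoiled.

In every other separator choose an unspoiled window. It occurs in $x'$ at
its position within that separator, and also at the position to which the
edits carry it. Call the separator \emph{displaced} if these positions
differ. Edits preserve the order of unspoiled windows, so the displaced
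separators give a self-matching of $x'$. Hence there are at most $g$ of
them.

In each separator that is neither broken nor displaced, cut after the
first letter of the chosen window. No edit crosses a cut, and the cut
occupies the same place within the separator in $x$ and in $x'$. The path
thus splits into paths between corresponding segments of $x$ and $x'$.

\emph{Counting edits.} If a segment contains just the zone $i$, its edits
can be performed inside $c_i$, where they lead to $c_i'$. By
\eqref{eq:trianglefree}, there are at least $d_i$ of them. If a segment
contains $z\ge2$ zones, their contribution to $\sum d_i$ is at most
$2z\le4(z-1)$. Each of the $z-1$ separators between them is broken or
displaced, and the segment has at least four edits per broken separator.
Summing over the segments gives $\sum_id_i\le2t+4g$.
\end{proof}

\section{Words with different references}\label{sec:different}

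This section puts a probability distribution on views and proves the two
estimates for conflicts that are not covered by
Proposition~\ref{prop:common}.

\subsection{Components of a conflict}

\begin{lemma}[Components]\label{lem:components}
Words $x,x'$ in conflict can be written as
\[
   x=A_0u_1A_1\cdots u_sA_s,\qquad x'=A_0u'_1A_1\cdots u'_sA_s,
\]
where $u_i'$ is obtained from $u_i$ by $e_i\ge1$ edits and
$\sum_ie_i\le2t$. The words $A_1,\dots,A_{s-1}$ have length at least
$5W$, and the total length of all $u_i$ and $u_i'$ is $O(Kt)$. If
$e_i=1$, then $(u_i,u_i')\in\cR$.
\end{lemma}

\begin{proof}
Follow a path of at most $2t$ edits, maintaining such a factorization of
$x$ and the current word, with no condition on the lengths of the $A_i$.
At each step, combine the interval being edited and all factors $u_i'$
that it meets or touches into one factor. This adds at most $2b$ to the
total length of the factors in either word. At the end, merge consecutive
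factors that are fewer than $5W$ letters apart. There are fewer than $2t$
such merges.
\end{proof}

Fix one factorization for each unordered conflict. The pairs $(u_i,u_i')$
are its \emph{components}. A component is \emph{simple} if $e_i=1$ and
\emph{compound} otherwise. A position of $x$ is \emph{near} the component
if it is within $2W$ of $u_i$, and \emph{far} if it is near no component.
We use the same terms in $x'$, and for a move according to its site. The
near regions of different components are at least $W$ apart.

A \emph{patch} of $x$ is a window together with a word that replaces it.

\begin{lemma}[Counting patches]\label{lem:patches}
Let $x\in\Sigma^n$ and $s\le2t$. Consider sets of $s$ disjoint patches
with distinct starting positions and total length $O(Kt)$, whose
replacements are reached by $O(t)$ edits in total. There are at most
$K^{O(t)}N^s$ such sets. In particular, $x$ has at most $K^{O(t)}N^s$
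conflicts with $s$ components.
\end{lemma}

\begin{proof}
The starting positions can be chosen in
$\binom{n+1}s\le N^s(2et/s)^s\le e^{2t}N^s$ ways; the case $s=0$ is
trivial. The lengths of the windows and of their replacements are $O(t)$
nonnegative integers with sum $O(Kt)$, which leaves $K^{O(t)}$ choices.
Finally, the concatenation of the replacements is obtained from that of
the windows by deleting and inserting $O(t)$ letters. Choosing their
places among $O(Kt)$ positions, and the new letters, costs $K^{O(t)}$.
\end{proof}

\subsection{Random views}

Fix a real number $\pi$ and an integer $J$ with
\begin{equation}
   0<\pi\le1,\qquad N\pi^2\ge1,\qquad 1\le J\le t.
\label{eq:params}
\end{equation}
Give the views of $x$ the probabilities
\[
   \mu_x(D)=\frac{\pi^{|D|}}{Z(x)},\qquad Z(x)=\sum_D\pi^{|D|}.
\]
Removing moves from a view leaves a view. Hence, for every set $F$ of
moves,
\begin{equation}
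   \mu_x\{D:F\subseteq D\}\le\pi^{|F|}.
\label{eq:domination}
\end{equation}

\begin{lemma}[Far moves]\label{lem:far}
If $x$ and $x'$ are in conflict, their far moves correspond bijectively,
with the same sites and descriptions inside the words $A_i$. Views
consisting of far moves correspond to views. Moreover,
$Z(x)\le K^{O(t)}Z(x')$.
\end{lemma}

\begin{proof}
The letters within distance $2W$ of a far position lie in a single $A_i$,
which is common to both words. By Lemma~\ref{lem:site}, these letters
determine the moves with that site and their descriptions. Far sites in
one $A_i$ keep their distance. Far sites in different $A_i$ are more than
$4W$ apart in both words. This proves the first two claims.

The near positions of $x$ are covered by $O(t)$ intervals of length $W$.
Each interval contains the sites of $O(K^2)$ moves, and a view uses at
most one of them. So the near part of a view has $K^{O(t)}$ possible
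values, each of weight at most one. The far part is a view of $x'$.
\end{proof}

\begin{definition}[Obstructions]
Let $x$ and $x'$ be in conflict. A view of either word \emph{obstructs} a
component if the component is compound, or if the view contains a move
near it. The view is \emph{heavy} for the conflict if it obstructs at
least $J$ components, and \emph{light} otherwise. Let $P(x,x')$ be the
$\mu_x$-probability that a view of $x$ is heavy for the conflict.
\end{definition}

\subsection{The two estimates}

\begin{lemma}[Two heavy views]\label{lem:heavy}
For every regular $x$, summing over the words $x'$ in conflict with $x$,
\[
   \sum_{x'}P(x,x')\,P(x',x)\le K^{O(t)}N^{2t}\pi^{2J}.
\]
\end{lemma}

\begin{proof}
A conflict with $s$ components has at most $2t-s$ compound ones. A heavy
view must therefore contain moves near at least $J-(2t-s)$ simple
components. These components can be chosen in at most $2^{2t}$ ways, and
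there are $O(K^2)$ moves near each. By \eqref{eq:domination}, both
$P(x,x')$ and $P(x',x)$ are at most $K^{O(t)}\pi^{J-2t+s}$. This bound is
trivially true when the exponent is not positive. By
Lemma~\ref{lem:patches}, the conflicts with $s$ components contribute at
most
\[
   K^{O(t)}N^s\pi^{2(J-2t+s)}
   =K^{O(t)}N^{2t}\pi^{2J}(N\pi^2)^{s-2t}.
\]
Now use $N\pi^2\ge1$ and sum over $s\le2t$.
\end{proof}

For light views we count references in place of words. Given a regular
$x$ and a word $c$, consider all $x'$ in conflict with $x$ and all views
$D'$ of $x'$ that have reference $c$ and are light for this conflict. Let
$\nu_x(c)$ be the largest of the weights $\mu_{x'}(D')$, or zero if there
is no such view.

\begin{lemma}[References of light views]\label{lem:light}
For every regular $x$,
\[
   \sum_c\nu_x(c)\le K^{O(t)}\,\pi^{-2t}\,(N\pi^2)^{J-1}.
\]
\end{lemma}

\begin{proof}
For each $c$ with $\nu_x(c)>0$, fix $x'$ and $D'$ attaining the maximum.
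We describe $c$ by a view $D^*$ of $x$ and a few patches.

\emph{The view.} Call a component \emph{rough} if a periodic window of
$x$ starts near it. By Lemma~\ref{lem:regular}, all periodic windows
start within $K$ of one of at most $g$ positions. Since near regions are
at least $W$ apart, at most $g$ components are rough. Call a component
\emph{free} if it is neither rough nor obstructed by $D'$.

A free component is a single edit of $x$. By Lemma~\ref{lem:site}, it
describes a move of $x$ whose site is within $2K$ of its start. Let $D^*$
consist of these moves together with the far moves of $D'$, transferred
to $x$ by Lemma~\ref{lem:far}. The site of a new move is more than
$2W-2K\ge W$ from all the other sites. Thus $D^*$ is a view of $x$.

\emph{The patches.} For every component that is not free, take the
smallest window of $x'$ containing $u_i'$ and the frames of the moves of
$D'$ near it. Replacing $u_i'$ by $u_i$ turns it into a window of $x$.
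The patch replaces this window of $x$ by the window of $x'$ with those
moves made.

A patch extends at most $2W+2K$ letters beyond its component. A far move
of $D'$ has its site more than $2W$ from every component and at least $W$
from every near site of $D'$. It follows that the patches and the frames
of $D^*$ are pairwise disjoint. Applying all of them to $x$ gives
$x'[D']=c$. So $D^*$ and the patches determine $c$.

The view $D'$ has $O(t)$ near moves, because the near positions are
covered by $O(t)$ intervals of length $W$. Hence Lemma~\ref{lem:patches}
applies to the patches. If $D'$ obstructs $j$ components, there are at
most $j+g$ patches. They can be chosen in at most
$K^{O(t)}N^{j+g}=K^{O(t)}N^j$ ways.

\emph{The weights.} Suppose that $j_1$ of the obstructed components are
simple and $j_2$ are compound, and that $f$ components are free. Then
$f+j_1+2j_2\le2t$, and $D'$ has at least $j_1$ near moves. Therefore
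\[
   |D'|\ge|D^*|-f+j_1\ge|D^*|-2t+2j.
\]
Together with Lemma~\ref{lem:far}, this gives
\[
   \nu_x(c)=\mu_{x'}(D')\le K^{O(t)}\pi^{2j-2t}\mu_x(D^*).
\]
The probabilities $\mu_x(D^*)$ sum to one. Summing also over the patches
and over $j<J$, we obtain
\[
   \sum_c\nu_x(c)\le K^{O(t)}\sum_{j<J}N^j\pi^{2j-2t},
\]
and the last term of this sum is the largest.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

We first combine the preceding results to prove Theorem~\ref{thm:main}.
We then give the much simpler reduction in the opposite direction, and
deduce Theorems~\ref{thm:equiv} and~\ref{thm:bch}.

\subsection{Selecting the code}

\begin{proposition}[Selection]\label{prop:select}
Suppose $\{0,1\}^m$ has a colouring with $Q$ colours as in
Theorem~\ref{thm:main}, and let $\pi,J$ satisfy \eqref{eq:params}. Put
\[
   M=\max\bigl\{Q\,\pi^{-2t}(N\pi^2)^{J-1},\ N^{2t}\pi^{2J}\bigr\}.
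\]
Then some code correcting $t$ edits has at least $q^n/(K^{O(t)}M)$ words.
\end{proposition}

\begin{proof}
\emph{Keys.} A reference $c$ of a word of length $n$ has length at most
$n+b(n/W+1)<2n$, so it has at most $m$ neighbours. Number them once and
for all. For a view $D$ of a regular word $x$ with reference $c$, the set
$L(x,D)$ is then a vector in $\{0,1\}^m$. The \emph{key} of the view is
the pair consisting of $c$ and the colour of this vector. By
Lemma~\ref{lem:injective}, distinct views of one word have distinct keys.
By Proposition~\ref{prop:common} and the identity $2t'=2t+4g$, views of
two conflicting words also have distinct keys.

Let $\theta=1/(K^{C_0t}M)$ for a sufficiently large constant $C_0$. Give
each key $\kappa$ an independent uniform variable $U_\kappa\in[0,1]$. A
view $D$ of $x$ with key $\kappa$ is \emph{active} if
$U_\kappa\le\theta\mu_x(D)$.

\emph{The code.} A view $D$ of $x$ is \emph{threatened} if some $x'$ in
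conflict with $x$ has an active view $D'$ such that, for this conflict,
\begin{enumerate}
\item[(i)] $D'$ is light, or
\item[(ii)] both $D$ and $D'$ are heavy.
\end{enumerate}
Let $\cC$ consist of the regular words that have an active view which is
not threatened. Suppose two words of $\cC$ were in conflict, and take
such a view of each. If one of these views is light, it threatens the
other by (i). Otherwise both are threatened by (ii). This contradiction
shows that $\cC$ corrects $t$ edits.

\emph{Its size.} Fix a regular $x$. The views that can threaten a view
$D$ of $x$ have keys different from that of $D$. So the events that $D$
is active and that $D$ is threatened are independent.

Fix a key with reference $c$. All views with this key depend on the same
variable, so the probability that at least one of them causes (i) is at
most $\theta\nu_x(c)$. Each reference has $Q$ keys. Thus (i) has
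probability at most $\theta Q\sum_c\nu_x(c)$. Averaged over $D$ with
weights $\mu_x(D)$, the probability of (ii) is at most
$\theta\sum_{x'}P(x,x')P(x',x)$. By Lemmas~\ref{lem:light}
and~\ref{lem:heavy}, each of these bounds is at most $1/8$ when $C_0$ is
large. Consequently
\[
   \sum_D\Pr[D\text{ is active and not threatened}]\ge\tfrac34\theta.
\]
Distinct views of $x$ are active independently. The sum, over unordered
pairs of views, of the probability that both are active is therefore at
most $\theta^2/2$. Bonferroni's inequality now gives
$\Pr[x\in\cC]\ge3\theta/4-\theta^2/2\ge\theta/2$. By
Lemma~\ref{lem:regular}, the expected size of $\cC$ is at least
$\theta q^n/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\eta=0$, choose regular words greedily. By Lemma~\ref{lem:patches},
each has at most $K^{O(t)}N^{2t}$ conflicts, which gives the bound.

Otherwise put $\sigma=\eta t$, so that $0<\sigma\le t$ and
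$Q\le N^{2t-\sigma}$. Choose
\[
   J=\lceil\sigma/2\rceil,\qquad
   u=\frac{\sigma+1-J}{t+1},\qquad \pi=N^{-u/2}.
\]
Then $0<u<1$ and \eqref{eq:params} holds. The first entry in the
definition of $M$ is at most $N$ raised to the power
\[
   2t-\sigma+tu+(J-1)(1-u)=2t-Ju,
\]
and the second entry equals $N^{2t-Ju}$. Since
$\sigma/2\le J<\sigma/2+1$ and $\sigma\le t$,
\[
   Ju=\frac{J(\sigma+1-J)}{t+1}
   \ge\frac{\sigma(\sigma+2)}{4(t+1)}
   \ge\frac{\sigma^2}{4t}=\frac{\eta^2t}4 .
\]
Apply Proposition~\ref{prop:select}, noting that $\log K=O(\log\log N)$.
\end{proof}

\subsection{From deletions to substitutions}

\begin{proposition}[The converse]\label{prop:converse}
There is a constant $c_q>0$ such that the following holds for all
sufficiently large $n$. If $\rdel(n,t)\le c_qn$ and $m\le2c_qn$ is even,
then
\[
   \rham(m,t)\le\rdel(n,t)+\log(m+1)+1.
\]
\end{proposition}

\begin{proof}
Write the lengths of the runs of a word as $2a_i-1+\epsilon_i$, where
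$a_i\ge1$ and $\epsilon_i\in\{0,1\}$. Put two words of length $n$ in the
same class if their runs have the same letters and the same $a_i$. A
class is then parametrized by all binary vectors $\epsilon$ of a certain
length and weight. If two such vectors are at Hamming distance at most
$2t$, the corresponding words have a common subsequence of length at
least $n-t$: take the shorter version of each run.

Call a class \emph{balanced} if its vectors have at least $c_qn$ zeros
and at least $c_qn$ ones. Name two of the letters $0$ and $1$, and split
a word into blocks of five letters. Each block equal to $01001$ contains
a whole run of length one and a whole run of length two. By the Chernoff
bound, for small enough $c_q$ the unbalanced classes contain at most a
fraction $2^{-c_qn-1}$ of all words.

Let $\cC$ be an optimal deletion code, with redundancy $R\le c_qn$. At
least half of $\cC$ lies in balanced classes. So $\cC$ has relative
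density at least $2^{-R-1}$ in some balanced class, whose vectors have
weight $w$, say. Choose uniformly a set $T$ of $m$ coordinates and an
assignment of weight $w-m/2$ to the other coordinates. Completing it by a
uniform vector of weight $m/2$ on $T$ gives a uniform element of the
class. Hence, for some $T$ and some assignment, at least
$2^{-R-1}\binom m{m/2}\ge2^{m-R-1}/(m+1)$ completions belong to $\cC$.
Their restrictions to $T$ are at pairwise distance more than $2t$.
\end{proof}

\subsection{The leading coefficients}

Let $\cR$ consist of the insertions and deletions of single letters. A
code correcting $t$ edits for this rule set corrects $t$ deletions.

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Consider a sequence of pairs $(n,t)$ in the given regime. Multiplying $n$
by a constant, and $t$ by $1+O(1/\log N)$, changes $t\log(n/t)$ by a
factor $1+O(1/\log N)$. The new pairs below lie in the same regime; in
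the linear regime $\tau$ is replaced by a number that tends to zero with
$\tau$. Also, $\log n=o(t\log N)$ because $t\to\infty$.

For the upper bound, take $m$ and $t'$ as in Theorem~\ref{thm:main}, and
a binary code of length $m$ with redundancy $h=\rham(m,t')$. A given
vector lies outside $Q=\lceil m2^h\rceil$ random translates of this code
with probability at most $e^{-m}<2^{-m}$. So some $Q$ translates cover
$\{0,1\}^m$. Colour each vector by the first translate containing it.
This colouring satisfies the hypothesis of Theorem~\ref{thm:main}, and
$\log Q\le(\lham+o(1))\,t\log N$. In the linear regime, $o(1)$ denotes a
quantity that vanishes as $n\to\infty$ and then $\tau\to0$. Since
$1\le\lham\le2$, we get $\eta\ge2-\lham-o(1)$, and the bound follows.

For the lower bound, consider pairs $(m,t)$ in the regime. Shortening
shows that $\rham(m,t)$ is nondecreasing in $m$, so we may round $m$ up
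to an even number. Put $n=\lceil m/(2c_q)\rceil$. By \eqref{eq:greedy},
$\rdel(n,t)\le c_qn$ once $n/t$ is large.
Proposition~\ref{prop:converse} then gives $\lham\le\ldel$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bch}]
Colour $\{0,1\}^m$ by the syndromes of a shortened binary BCH code of
designed distance $2t'+1$. This uses $Q\le(2m)^{t'}$ colours. Since
$\log N=(1-\gamma)\log n\ge\frac12\log n$, we have
$\log Q\le t\log n+O(t)$. Therefore
\[
   \eta\ge\frac{1-2\gamma}{1-\gamma}-O\Bigl(\frac1{\log n}\Bigr).
\]
Substitute this in Theorem~\ref{thm:main}.
\end{proof}

\section{Related work}\label{sec:related}

The starting point of this paper is the work of En Gad~\cite{EnGad}. From
it we take the restriction to words with few repeated substrings, the
treatment of all errors as local replacements, and the separate handling
of edits that lie close together. He also suggests BCH codes as the model
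for a further improvement, through a structured linear map on substring
counts. Our use of them is different. There is no single map on all
words, and a BCH syndrome is compared only between words that share a
reference.

Earlier improvements of \eqref{eq:greedy} exploit the local sparsity of
the confusability graph~\cite{Alon,KTW}, as Jiang and Vardy~\cite{JV} did
in the Hamming metric. They gain a factor that is logarithmic in the
degree of the graph. For bursts of a fixed length, see the constructions
of Ye et al.~\cite{YeBursts} for two bursts and the bounds of Wang et
al.~\cite{WangBursts} for several.

On the algorithmic side, Guruswami and H\aa stad~\cite{GH} matched the
greedy coefficient for two deletions. For every fixed $t$, it has
recently been matched by Bui, Wang, Hagiwara and Vu~\cite{BWHV}, by
Gabrys, Singhvi and Yaakobi~\cite{GSY}, and by Xie and Chen~\cite{XC}.

Synchronization strings~\cite{HS} also turn codes for substitutions into
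codes for insertions and deletions. They attach an index to every letter,
which costs a number of bits linear in $n$. Our references play the role
of such an index without being transmitted. Bounding monotone
self-matchings, as in our definition of regular words, is an idea from
that line of work and from the document exchange protocol of Cheng, Jin,
Li and Wu~\cite{CJLW}.

Choosing random centres and discarding points close to a competing centre
is familiar from Mat\'ern's point processes~\cite{Matern} and from
low-diameter decompositions of graphs~\cite{LS}. The distribution $\mu_x$
is a hard-core model. The converse in Proposition~\ref{prop:converse}
combines two classical ideas: errors that only change run lengths act on
a vector of fixed length, as in Levenshtein's codes for deletions of one
prescribed symbol~\cite{Lev65}, and a dense code is dense in some layer,
as in the Bassalygo--Elias argument~\cite{Bassalygo}.

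\section{Further questions}\label{sec:questions}

First, is $\ldel=\lham$? Theorem~\ref{thm:equiv} shows that the two
coefficients equal $2$ together, but it transfers only part of a gain. In
the regime $\gamma=0$, where $\lham=1$, it leaves
$1\le\ldel\le7/4$. The loss comes from two sources, the factor
$\pi^{-2t}$ and the obstructed edits. Decreasing $\pi$ makes obstructions
rarer but increases that factor.

Second, what happens when the edit graph has triangles?
Proposition~\ref{prop:common} then fails, because one edit can replace a
neighbour of the reference by another and so change two coordinates.
Substitutions over a large alphabet are such a rule set. For them the
best coefficient of $\log n$ that we know for fixed $t\ge2$ is
Yekhanin's $2t-2$~\cite{Yekhanin}. Extending Theorem~\ref{thm:bch} to all
rule sets would thus be a major advance for nonbinary codes in the
Hamming metric. A smaller constant-factor gain for binary insertions,
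deletions and substitutions may be more accessible.

Third, can the transference be made efficient? An encoder following our
proof would have to find, among exponentially many references, a selected
one close to the given word. An efficiently searchable family of
references that satisfies Lemmas~\ref{lem:heavy} and~\ref{lem:light}
would be a first step towards explicit codes with coefficient below $2$.

\end{document}
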